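# Two transport noises make two-dimensional flow with no-slip walls exponentially mixing at every Reynolds number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the two-dimensional Navier–Stokes equations in a bounded domain, driven by a deterministic wall velocity and body force. The only randomness is Stratonovich transport noise. We prove that two generic transport fields, fixed once and for all, produce a unique invariant measure and exponential mixing. This holds for every viscosity, every strength of the driving and every nonzero noise amplitude. The domain may be any Lipschitz domain other than a disc or a concentric annulus.

## 1. Introduction

Droniou, Le and Wichmann [DLW] ask whether a boundary-driven fluid with transport noise has an invariant measure, whether it is unique, and how to construct it. They study a scheme for a prototype without inertia, in which two solutions driven by the same noise never move apart. For turbulence, the relevant case is the Navier–Stokes system at high Reynolds number, where this contraction is lost. We answer their questions for that system in two dimensions.

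### 1.1 The result

Let $O\subset\mathbb R^2$ be a bounded connected Lipschitz domain. Let $\mathcal V$ be the space of smooth divergence-free fields with compact support in $O$, and let $H$ and $V$ be its closures in $L^2$ and $H^1$. We write $(\cdot,\cdot)$ and $|\cdot|$ for the $L^2$ product and norm, and $\|v\|=|\nabla v|$. The noise fields belong to the Fréchet space
$$\mathcal X=\{\sigma\in C^\infty(\overline O;\mathbb R^2):\ \operatorname{div}\sigma=0,\ \sigma|_{\partial O}=0\}.$$
With independent Brownian motions $W^1,W^2$, consider
$$
\begin{gathered}
du+[(u\cdot\nabla)u-\nu\Delta u-f]\,dt+d\nabla\pi=\sum_{k=1}^2\varepsilon_k(\sigma_k\cdot\nabla)u\circ dW^k,\\
\operatorname{div}u=0,\qquad u|_{\partial O}=g_0|_{\partial O}.
\end{gathered}\tag{1}
$$

**Theorem 1.** *Assume that $O$ is not a disc or a concentric annulus. Let $\sigma_1\in\mathcal X$ have only isolated zeros in $O$. There is a dense $G_\delta$ set $\mathcal R\subset\mathcal X$, depending only on $O$ and $\sigma_1$, with the following property.*

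*Let $\sigma_2\in\mathcal R$. For all $\nu>0$, $\varepsilon_1,\varepsilon_2\neq0$, $g_0\in H\cap H^1(O)$ and $f\in L^2(O)\cap C^\infty(O)$, equation (1) has exactly one invariant probability measure $\mu$ on $H$. There are $C,c>0$, depending on these data, such that*
$$
\big|\mathbb E\Phi(u_t)-\mu(\Phi)\big|\le C(1+|u_0|^2)e^{-ct},\qquad
\mathbb E\Big|\frac1t\int_0^t\Phi(u_s)\,ds-\mu(\Phi)\Big|^2\le\frac{C(1+|u_0|^2)}{t}
$$
*for all $u_0\in H$, all $t>0$ and all 1-Lipschitz $\Phi:H\to[-1,1]$.*

A generic $\sigma_1\in\mathcal X$ has isolated zeros. Indeed, by Sard's theorem, nondegeneracy of the zeros in a given compact subset of $O$ is an open dense condition. On the unit square one may take for $\sigma_1$ the single vortex used in the experiments of [DLW]. The theorem then covers the driven cavity with a regularised lid profile.

Without noise, uniqueness fails whenever the flow has two steady states or a nonconstant periodic orbit. The theorem says that arbitrarily weak random stirring, which does no work on the fluid, always selects one statistical equilibrium.

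The theorem does not cover non-Newtonian stresses, three dimensions or a single noise field. Discs and annuli are excluded because there every transport field conserves angular momentum, which obstructs our controllability argument.

### 1.2 Previous results

**Additive noise on the torus.** Hairer and Mattingly [HM06, HM08] proved unique ergodicity and exponential mixing with a number of Brownian motions independent of $\nu$. Kuksin, Nersesyan and Shirikyan [KNS] treated bounded degenerate noise. Gerasimovics and Hairer [GH] extended the Hörmander theory to multiplicative noise given by smooth maps $H\to H$, which excludes transport noise.

**Domains with walls.** For no-slip walls and white-in-time noise, the uniqueness theorems require the noise to act directly on a set of determining modes, whose size grows as $\nu\to0$; see [KS, GMR, FZ]. Liu, Xiang and Zhang [LXZ] treat localised additive forcing with sufficiently many modes under Navier-slip conditions.

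**Transport noise.** Luo [Lu] proved enhanced dissipation for the Navier–Stokes equations with suitably chosen small-scale noise. Coti Zelati, Hairer and Villringer [CHV] characterised enhanced dissipation for linear equations. The paper [DLW] proves that its scheme has at most one invariant measure, and [LZ] proves finite-time convergence of related schemes.

To my knowledge, Theorem 1 is new in two respects.

1. It is the first unique ergodicity theorem for the driven Navier–Stokes equations at arbitrary Reynolds number with pure transport noise of arbitrary amplitude.
2. For any type of white noise, it is the first such theorem with no-slip walls and a finite number of Brownian motions independent of the Reynolds number.

The appendix also settles the existence question that [DLW] leave open for their scheme.

### 1.3 Idea of the proof

The linearised equation is a strict contraction, except for the stretching term $(w\cdot\nabla)u$. This term has the same form as the noise. We show that every direction invisible to the noise is also invisible to the stretching term. The linearised flow therefore contracts modulo the directions the noise can control, and we never need the Malliavin matrix to be nondegenerate.

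Because of the pressure, the noise operators do not form a representation of the Lie algebra of vector fields. Section 2 shows that their Lie algebra nevertheless contains approximate brackets of high-frequency wave packets. Section 3 computes the limit of these brackets and deduces a rigidity theorem. Sections 4–8 contain the stochastic analysis.

## 2. The Lie algebra of the noise

Write $\nabla^\perp=(-\partial_2,\partial_1)$ and $\{a,b\}=\nabla^\perp a\cdot\nabla b$. Let $P$ be the orthogonal projection of $L^2$ onto $H$, and let $Q=I-P$. Operators are extended complex-linearly, and the pairing $(\cdot,\cdot)$ complex-bilinearly.

The flow $\Xi_t$ of $\sigma\in\mathcal X$ preserves $O$ and area. Hence $D_\sigma=\sigma\cdot\nabla$, the generator of $u\mapsto u\circ\Xi_t$, is skew-adjoint on $L^2$, and its domain contains $H^1$. Put
$$M_\sigma u=(u\cdot\nabla)\sigma,\qquad B_\sigma=D_\sigma-QM_\sigma P+PM_\sigma^TQ .$$
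The operator $B_\sigma$ is skew-adjoint on the same domain.

**Lemma 2.** *$B_\sigma$ commutes with $P$. Its restriction to $H$ equals $PD_\sigma$ and has $\mathcal V$ as a core. Moreover*
$$[D_\sigma,P]=QM_\sigma P+PM_\sigma^TQ.\tag{2}$$

*Proof.* The group $u\mapsto(\nabla\Xi_t)^{-1}u\circ\Xi_t$ has generator $D_\sigma-M_\sigma$. It preserves $\mathcal V$, hence $H$, and so $\mathcal V$ is a core for its generator on $H$. On $H\cap\operatorname{dom}D_\sigma$ we have $B_\sigma=(D_\sigma-M_\sigma)+PM_\sigma$, a bounded perturbation of that generator. Thus the orthogonal group $e^{tB_\sigma}$ preserves $H$, and so it commutes with $P$. Identity (2) restates $[B_\sigma,P]=0$. ∎

Let $\mathfrak A$ be the algebra of bounded operators generated by $P$ and by multiplications by matrices with entries in $C^\infty(\overline O)$. By (2), $[D_\sigma,\mathfrak A]\subset\mathfrak A$. Hence
$$\mathfrak L=\{D_\sigma+\Gamma:\ \sigma\in\mathcal X_{\mathbb C},\ \Gamma\in\mathfrak A\}$$
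is a Lie algebra. It acts on the common domain of all products of operators $D_\sigma$, which contains $C^\infty(\overline O)$. We give $\mathfrak L$ the operator norm from $H^1$ to $L^2$.

Let $\mathfrak g\subset\mathfrak L$ be the real Lie algebra generated by $B_{\sigma_1}$ and $B_{\sigma_2}$. Iterated brackets of operators $B_\sigma$ commute with $P$ and are skew-symmetric. By density of $C^\infty(\overline O)$ in $H^1$, any two of them satisfy
$$([X,Y]u,\varphi)=(Xu,Y\varphi)-(Yu,X\varphi),\qquad u,\varphi\in H^1.\tag{3}$$

**Wave packets.** Let $O'=O\setminus\{\sigma_1=0\}$. By the flow-box theorem, $O'$ is covered by countably many discs $\mathbb D\Subset O'$ on each of which $\sigma_1\cdot\nabla\theta_0=1$ for some smooth $\theta_0$. Write $\sigma_1=\nabla^\perp\psi_1$ on $\mathbb D$ and set
$$\theta_j=\theta_0+j\psi_1,\qquad j=0,\dots,5 .$$
Then $\sigma_1\cdot\nabla\theta_j=1$, and the six gradients $\nabla\theta_j$ are pairwise non-parallel at each point of $\mathbb D$.

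Let $\mathcal I$ be the countable set of pairs $(a,\theta)$, where $\theta$ is one of these phases on one of these discs and $a$ runs through a countable dense subset of $C_c^\infty(\mathbb D;\mathbb R)$. For such a pair put
$$b=b_\lambda=\nabla^\perp(ae^{i\lambda\theta}),\qquad Y_\lambda=[B_b,B_{\bar b}].$$
Define $\mathcal R$ as the set of $\sigma_2\in\mathcal X$ such that, for every $(a,\theta)\in\mathcal I$,
$$\operatorname{dist}(Y_\lambda,\mathfrak g_{\mathbb C})<1\quad\text{for some arbitrarily large values of }\lambda.\tag{4}$$

**Proposition 3.** *$\mathcal R$ is a dense $G_\delta$ subset of $\mathcal X$.*

*Proof.* We separate approximate eigenvectors of $\mathbf a=[B_{\sigma_1},\cdot\,]$ by a polynomial, in the spirit of Kuranishi's two-generator argument [Ku].

Fix $(a,\theta)$ and $\lambda_0\in\mathbb N$. Consider the set of $\sigma_2$ for which the inequality in (4) holds for some $\lambda\ge\lambda_0$. It is open, because each Lie polynomial in $B_{\sigma_1},B_{\sigma_2}$ depends continuously on $\sigma_2$. By Baire's theorem it suffices to prove that it is dense.

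Let $\mathcal T$ be the class of $\lambda$-dependent operators
$$D_{\nabla^\perp(\alpha e^{i\lambda\theta})}+\sum_{\text{finite}}\lambda^k\,\Gamma\,e^{i\lambda\theta}m\,\Gamma',\qquad 0\le k\le2 .$$
Here the function $\alpha$ and the matrices $m$ are smooth with compact support in $\mathbb D$, the operators $\Gamma,\Gamma'$ lie in $\mathfrak A$, and none of these depends on $\lambda$. Clearly $B_b\in\mathcal T$.

The class $\mathcal T$ is invariant under $\mathbf a-i\lambda$. Indeed, since $\sigma_1\cdot\nabla\theta=1$, the operation $[D_{\sigma_1},\cdot\,]-i\lambda$ differentiates only $\alpha,m,\Gamma,\Gamma'$. Commutators with the fixed operator $B_{\sigma_1}-D_{\sigma_1}\in\mathfrak A$ preserve $\mathcal T$ by (2).

All coefficients of an element of $\mathcal T$ are $O(\lambda^3)$ in $C^1$. So, by (2), the bracket of any two operators taken from $\mathcal T$, from its conjugate class, or from the fixed elements of $\mathfrak L$ has norm $O(\lambda^6)$.

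Given $\sigma_2$ and $N$, put $\sigma_2^\lambda=\sigma_2+\lambda^{-N}(b+\bar b)$. This tends to $\sigma_2$ in $C^{N-2}$. Choose a polynomial $q$ that vanishes to order $N+7$ at $0$ and at $-i$, and such that $q-1$ vanishes to order $N+7$ at $i$. The operator
$$Z=\lambda^Nq(\mathbf a/\lambda)B_{\sigma_2^\lambda}$$
and its conjugate belong to the complexified Lie algebra of the pair $(\sigma_1,\sigma_2^\lambda)$. Expand $q$ at $0$, $i$ and $-i$. This shows that $Z-B_b$ is a linear combination, with coefficients $O(\lambda^{-7})$, of finitely many operators
$$\mathbf a^jB_{\sigma_2},\qquad(\mathbf a-i\lambda)^jB_b,\qquad(\mathbf a+i\lambda)^jB_{\bar b}.$$
Hence $[Z,\bar Z]-Y_\lambda=O(\lambda^{-1})$. Since $N$ is arbitrary, density follows. ∎

From now on $\sigma_2\in\mathcal R$.

## 3. Rigidity and weak mixing

Let $\partial=\frac12(\partial_1-i\partial_2)$. For a divergence-free field, written locally as $u=\nabla^\perp p$, define the complex strain
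$$w[u]=\partial^2p=\tfrac14(\partial_1u_2+\partial_2u_1+2i\,\partial_1u_1).$$
Note that $\bar\partial^2w[u]=\Delta^2p/16$ is real.

**Lemma 4.** *Let $u\in H\cap H^1\cap C^\infty(O)$ and $\varphi\in H$ satisfy $(Xu,\varphi)=0$ for all $X\in\mathfrak g$. Put $w=w[u]$ and $\tilde w=w[\varphi]$. Then, as distributions on $O'$,*
$$w\nabla\tilde w=\tilde w\nabla w,\tag{5}$$
$$w\,\partial\overline{\tilde w}-\tilde w\,\partial\bar w+\bar w\,\partial\tilde w-\overline{\tilde w}\,\partial w=0.\tag{6}$$
*If $\varphi\in V$, these identities hold on all of $O$.*

*Proof.* Fix $(a,\theta)\in\mathcal I$. Put $n=\nabla\theta/|\nabla\theta|$, $\tau=n^\perp$ and $R=n\otimes\tau+\tau\otimes n$.

*Step 1: the projection of a wave packet.* The whole-plane Leray projection has symbol $\xi^\perp\otimes\xi^\perp/|\xi|^2$. Its value and its $\xi_j$-derivative at $\xi=\nabla\theta$ are
$$P_0=\tau\otimes\tau,\qquad P_j=-\tau_jR/|\nabla\theta| .$$
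For $F\in C_c^\infty(\mathbb D)$, the standard expansion of a pseudodifferential operator on an oscillating function [Sh, §18] gives
$$e^{-i\lambda\theta}P(e^{i\lambda\theta}F)=P_0F+\frac1{i\lambda}\Lambda F+O(\lambda^{-2}),\qquad\Lambda=\sum_j\big(P_j\partial_j+\tfrac12(\partial_jP_j)\big),\tag{7}$$
in $C^\infty_{\rm loc}(\mathbb D)$.

We check that the boundary does not affect (7). The whole-plane projection is $\nabla^\perp\Psi$ with $\Psi=\Delta^{-1}\operatorname{curl}(e^{i\lambda\theta}F)$. By nonstationary phase, $\Psi$ and its derivatives are $O(\lambda^{-\infty})$ away from $\operatorname{supp}F$. Let $\chi\in C_c^\infty(O)$ equal 1 near that support. The two projections differ by $Q\nabla^\perp((1-\chi)\Psi)$. This field is harmonic and is $O(\lambda^{-\infty})$ in $L^2$, hence also in $C^\infty_{\rm loc}$.

*Step 2: the limit of the brackets.* First let $\varphi\in\mathcal V$ be arbitrary. We have $D_bu=e^{i\lambda\theta}(i\lambda F+G)$ with
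$$F=a|\nabla\theta|\partial_\tau u,\qquad G=\nabla^\perp a\cdot\nabla u .$$
Define $\tilde F,\tilde G$ in the same way from $\varphi$. By (3),
$$(Y_\lambda u,\varphi)=2i\operatorname{Im}(PD_bu,D_{\bar b}\varphi).$$
Hence (7) gives
$$\lim_{\lambda\to\infty}\frac{(Y_\lambda u,\varphi)}{i\lambda}=2\int\big(P_0F\cdot\tilde G-P_0G\cdot\tilde F\big)-2\int\Lambda F\cdot\tilde F .$$
With summation over $i,l$, the first term equals
$$\int\{\theta,a^2\}(P_0)_{il}\{u_i,\varphi_l\}=-\int a^2|\nabla\theta|\,\partial_\tau\big[(P_0)_{il}\{u_i,\varphi_l\}\big].$$
After integration by parts, and since $R$ is symmetric, the second term equals
$$\int a^2|\nabla\theta|\,\big[R\,\partial_\tau(\partial_\tau u)\cdot\partial_\tau\varphi-R\,\partial_\tau u\cdot\partial_\tau(\partial_\tau\varphi)\big].$$

Write $\partial_\tau\tau=\kappa n$, so that $\partial_\tau P_0=\kappa R$. The derivatives of the frame contribute $\mp a^2|\nabla\theta|\,\kappa R_{il}\{u_i,\varphi_l\}$ to the two integrands, and they cancel. We may therefore freeze the frame $(n,\tau)$ at each point.

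Let $p,\tilde p$ be stream functions of $u,\varphi$. For linear differential expressions $L_1,L_2$ write
$$L_1p\wedge L_2p=L_1p\,L_2\tilde p-L_1\tilde p\,L_2p .$$
In the frozen frame $u=(-p_\tau,p_n)$, and we obtain
$$\lim_{\lambda\to\infty}\frac{(Y_\lambda u,\varphi)}{i\lambda}=\int a^2|\nabla\theta|\,E,\tag{8}$$
where
$$
\begin{aligned}
E&=-\partial_\tau(p_{nn}\wedge p_{n\tau})-p_{\tau\tau\tau}\wedge p_{n\tau}-p_{n\tau\tau}\wedge p_{\tau\tau}\\
&=p_{n\tau}\wedge(\Delta p)_\tau-(p_{nn}-p_{\tau\tau})\wedge p_{n\tau\tau}.
\end{aligned}
$$

By (7), the term of order $\lambda^2$ in $\bar b\otimes PD_bu$ is real. So $\lambda^{-1}\operatorname{Im}D_{\bar b}PD_bu$ is bounded in $L^2$. Thus (8) extends to all $\varphi\in H$, with $E$ a distribution.

*Step 3: varying the direction.* Regard $n$ as a unit complex number $\zeta$. Then $\partial_n=\zeta\partial+\bar\zeta\bar\partial$ and $\partial_\tau=i(\zeta\partial-\bar\zeta\bar\partial)$. Therefore
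$$p_{n\tau}=i(\zeta^2w-\bar\zeta^2\bar w),\quad p_{nn}-p_{\tau\tau}=2(\zeta^2w+\bar\zeta^2\bar w),\quad(\Delta p)_\tau=4i(\zeta\bar\partial w-\bar\zeta\partial\bar w),$$
and
$$E=4\operatorname{Re}\Big[\zeta^5\,w\wedge\partial w-3\zeta^3\,w\wedge\bar\partial w+\zeta\,(w\wedge\partial\bar w+\bar w\wedge\partial w)\Big].$$

Under the hypothesis of the lemma, (4) forces the limit in (8) to vanish. By density and polarisation in $a$, we get $E=0$ on $\mathbb D$ for each of the six phases. Now $\zeta^5E$ is a polynomial of degree five in $\zeta^2$, and the six values of $\zeta^2$ are distinct at each point. Their Vandermonde matrix has a smooth inverse, so all coefficients vanish. This gives (5) and (6).

If $\varphi\in V$, the expressions in (5) and (6) lie in $H^{-1}_{\rm loc}(O)$. In two dimensions no nonzero distribution of this class is supported at a point. So the identities extend across the zeros of $\sigma_1$. ∎

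**Proposition 5 (rigidity).** *Let $u\in H\cap H^1\cap C^\infty(O)$ and $\varphi\in V$ satisfy $(Xu,\varphi)=0$ for all $X\in\mathfrak g$. Then $((v\cdot\nabla)u,\varphi)=0$ for every $v\in V$.*

*Proof.* Put
$$m=\sum_i\{u_i,\varphi_i\}=8\operatorname{Im}\big(w\overline{\tilde w}\big).$$
Since $\varphi\in H^1_0$, every $\psi\in C^\infty(\overline O)$ satisfies $((\nabla^\perp\psi\cdot\nabla)u,\varphi)=\int\psi m$. In particular $\int m=0$. Every $v\in\mathcal V$ has the form $\nabla^\perp\psi$, so it suffices to prove $m=0$.

By (5), on each component $U$ of $\{w\ne0\}$ we have $\tilde w=cw$ for a constant $c$. We must show that $c$ is real. Suppose it is not.

Then (6) gives $\partial(w/\bar w)=0$. An antiholomorphic function of modulus one is constant, so $w=\gamma r$ on $U$ with $r$ real and $\gamma$ a unimodular constant. Both $\bar\partial^2w$ and $c\,\bar\partial^2w$ are real, so $\bar\partial^2r=0$. That is, $r_{11}=r_{22}$ and $r_{12}=0$. Hence $r$ is a nonzero polynomial of the form $r_2|x|^2+r_1\cdot x+r_0$. Let $\Sigma$ be its zero set in the plane. By continuity of $w$, the set $U$ is a component of $O\setminus\Sigma$.

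*Case 1: $\Sigma$ is a line.* Choose coordinates in which $\Sigma=\{x_2=0\}$. On $U$ we then have
$$\partial_1\varphi_1=k_1x_2,\qquad\partial_1\varphi_2+\partial_2\varphi_1=k_2x_2$$
for constants $k_1,k_2$. Maximal horizontal segments in $U$ have both endpoints on $\partial O$. On almost every horizontal line, $\varphi$ vanishes at these endpoints. Integrating along the segments gives first $k_1=0$ and $\varphi_1=0$ on $U$, and then $k_2=0$. Thus $c=0$, a contradiction.

*Case 2: $\Sigma$ is empty, a point or a circle.* We claim that $w=\gamma r$ and $\tilde w=cw$ almost everywhere in $O$. If $\Sigma$ is empty or a point, this holds because $O\setminus\Sigma$ is connected.

If $\Sigma$ is a circle, it suffices to continue the two identities across each point $x_0\in\Sigma\cap O$. The circle splits a small disc about $x_0$ into two parts $U_\pm$. Suppose that the identities hold on $U_+$. The smooth function $w$ vanishes on the arc and has nonzero normal derivative there. After shrinking the disc, $w\ne0$ on $U_-$, so $\tilde w=c'w$ there.

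The singular part of $\bar\partial^2\tilde w$ is
$$\tfrac14(c-c')\,\gamma\,\mathsf n^2\,\partial_{\mathsf n}r\,ds,$$
where $ds$ is arclength on $\Sigma$ and $\mathsf n\in\mathbb C$ is the unit normal pointing into $U_+$. This must be real. The argument of $\mathsf n^2$ varies along the arc, so $c'=c$. By the argument above, $w$ is then a polynomial on $U_-$. It equals $\gamma r$, since both have the same Taylor series at $x_0$. This proves the claim.

It follows that $m=-8(\operatorname{Im}c)\,r^2$ almost everywhere, which contradicts $\int m=0$. ∎

Let $\mathcal G$ be the group of orthogonal operators on $H$ generated by $e^{tB_{\sigma_k}}$, for $t\in\mathbb R$ and $k=1,2$. The absence of finite-dimensional invariant subspaces plays a role here similar to its role in [CKRZ, CHV].

**Proposition 6 (weak mixing).** *For every $v\in H$, the weak closure of $\mathcal Gv$ contains $0$.*

*Proof.* We first show that every finite-dimensional $\mathcal G$-invariant subspace $F\subset H$ is zero. Such an $F$ lies in the domain of each $B_{\sigma_k}$ and is invariant under it. So $(Xu,\varphi)=0$ for all $u\in\mathcal V\cap F^\perp$, $\varphi\in F$ and $X\in\mathfrak g$.

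Fix $x_0\in O'$ and take it as the origin. Fields in $\mathcal V$ that vanish near $x_0$ are dense in $H$: normalise the stream function to vanish at $x_0$ and cut it off in a shrinking disc. Hence we can choose $u\in\mathcal V\cap F^\perp$ with any prescribed divergence-free germ at $x_0$.

Apply (5) to germs with $w=1$ and with $w=x_1$. This gives $w[\varphi]=0$ near $x_0$. So $\varphi$ has zero strain on the connected set $O'$, and it is an infinitesimal rigid motion. Since $\varphi\in H$, we have $\varphi\cdot\nabla\mathbf 1_O=0$ in $\mathbb R^2$, so the flow of $\varphi$ preserves $O$. As $O$ is bounded and is not a disc or a concentric annulus, $\varphi=0$.

Now consider the closed convex hull of $\{Uv\otimes Uv:U\in\mathcal G\}$ in the Hilbert–Schmidt operators. Its unique element of least norm is self-adjoint and commutes with $\mathcal G$. Its eigenspaces for nonzero eigenvalues are finite-dimensional and invariant, so this element is zero. Pairing with any finite-rank orthogonal projection $\Pi$ gives $\inf_U|\Pi Uv|^2=0$. ∎

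## 4. Solutions

From here on $x$ denotes the initial velocity. Put $B_k=\varepsilon_kB_{\sigma_k}$ and $D_k=\varepsilon_kD_{\sigma_k}$. This rescaling changes neither $\mathfrak g$ nor $\mathcal G$.

Extend each $X\in\mathfrak g$ to a bounded map $H\to V^*$ by $\langle Xa,\xi\rangle=-(a,X\xi)$. For $\xi\in V$ define
$$\langle Au,\xi\rangle=(\nabla u,\nabla\xi),\qquad\langle N(a,b),\xi\rangle=-((a\cdot\nabla)\xi,b),\qquad\mathcal L=-\nu A+\tfrac12\sum_kB_k^2 .$$
Let $\lambda_1$ be the first Stokes eigenvalue and $\Pi_n$ the projection onto the first $n$ Stokes eigenfunctions. Put
$$\mathcal Z=C([0,T];H)\cap L^2(0,T;V),\qquad\mathcal Y=L^2(0,T;V^*).$$
We understand (1) in its Itô form. This is the case $h=0$ of
$$du=\Big[\mathcal Lu-N(u,u)+f+\sum_kh_kB_ku\Big]dt+\sum_kB_ku\,dW^k,\qquad u_0=x,\quad u-g_0\in\mathcal Z,\tag{9}$$
where $h\in L^2(0,T;\mathbb R^2)$ is a deterministic control.

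### 4.1 A thin extension of the wall velocity

We may replace $g_0$ by a field $g\in g_0+V$ for which both
$$\|g\|_{L^4}\quad\text{and}\quad\beta=\Big(\sum_k|B_kg|^2\Big)^{1/2}\quad\text{are arbitrarily small.}\tag{10}$$
This is Hopf's construction. Modulo $V$ we have $g_0=\nabla^\perp G$ with $G\in H^2\cap H_0^1$. Let $\mathsf d$ be the distance to $\partial O$. Take $g=\nabla^\perp(\chi_\delta G)$, where $\chi_\delta$ is a standard cutoff equal to 1 near $\partial O$ and supported in $\{\mathsf d\le\delta\}$. Since $|\sigma_k|\le C\mathsf d$, we have the pointwise bounds
$$|g|\le C\Big(|\nabla G|+\frac{|G|}{\mathsf d}\Big)\mathbf 1_{\mathsf d\le\delta},\qquad|D_kg|\le C\Big(|\nabla^2G|+|\nabla G|+\frac{|G|}{\mathsf d}\Big)\mathbf 1_{\mathsf d\le\delta}.$$
Hardy's inequality gives (10) as $\delta\to0$.

### 4.2 A pathwise formulation

For $w\in V$ we have $2\langle\mathcal Lw,w\rangle+\sum_k|B_kw|^2=-2\nu\|w\|^2$. So by the linear variational theory [KR], the equation
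$$dw=(\mathcal Lw+F)\,dt+\sum_kB_kw\,dW^k,\qquad w_0=\xi,\tag{11}$$
has a unique solution with paths in $\mathcal Z$, for $\xi\in H$ and adapted $F$ with paths in $\mathcal Y$. Since $(B_kw,w)=0$, Itô's formula has no martingale term:
$$\frac d{dt}|w|^2+2\nu\|w\|^2=2\langle F,w\rangle.\tag{12}$$

Solve (11) for a countable dense rational subspace of deterministic data, and extend by continuity using (12). For almost every noise path this defines a bounded linear operator
$$L:H\times\mathcal Y\to\mathcal Z$$
such that $w=L(\xi,F)$ satisfies (12) for all data. For adapted $F$, the pathwise value $L(\xi,F)$ is the Itô solution. This is clear for elementary $F$, and it follows in general by approximation and (12).

Let $z$ solve the linear equation obtained from (9) by deleting the terms with $N$ and $h$, with $z_0=g$. Then (9) becomes the pathwise equation
$$u=z+L\Big(x-g,\,-N(u,u)+\sum_kh_kB_ku\Big).\tag{13}$$

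The classical two-dimensional argument applies to (13). The space $\mathcal Z$ embeds in $L^4_tL^4$, and $N$ is a bounded bilinear map from $L^4_tL^4$ to $\mathcal Y$. The contraction principle gives existence and uniqueness on short intervals. By (12), $y=u-z$ obeys
$$\frac d{dt}|y|^2+\nu\|y\|^2\le C\big(\|z\|_{L^4}^4+|h||\nabla z|\big)(1+|y|^2).$$
So the solution is global, and it is bounded in $g+\mathcal Z$ for bounded $(x,h)$.

By uniqueness the solution is adapted, and for $h=0$ it defines a Markov semigroup $\mathcal P_t$. By Girsanov's theorem and uniqueness, the solution with control $h$ is almost surely the uncontrolled solution driven by $W+\int_0^\cdot h$.

The same argument solves the linearised equation
$$w=L\Big(\xi,\,F-N(u,w)-N(w,u)+\sum_kh_kB_kw\Big).$$
Write $w=\mathcal J(\xi,F)$. The operator $\mathcal J:H\times\mathcal Y\to\mathcal Z$ is bounded. By the implicit function theorem, $u$ is pathwise a smooth function of $(x,h)$. The derivative of $u_t$ in $x$ and the derivative of $u_T$ in $h$ are
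$$J_t\xi=\mathcal J(\xi,0)(t),\qquad\mathcal Ae=\mathcal J\Big(0,\sum_ke_kB_ku\Big)(T).$$
Ladyzhenskaya's inequality gives $|\langle N(w,u),w\rangle|\le\frac\nu2\|w\|^2+\nu^{-1}|\nabla u|^2|w|^2$. Hence (12) yields
$$\|J_t\|\le\mathcal E_t:=\exp\Big(\frac1\nu\int_0^t|\nabla u|^2\Big),\qquad\|\mathcal A\|\le C\mathcal E_T\Big(\int_0^T|\nabla u|^2\Big)^{1/2}\le C\mathcal E_T^{4/3}.\tag{14}$$
Below, $h=0$ unless stated otherwise.

### 4.3 Moments, compactness and interior regularity

Put $\eta=16/\nu^2$. By (10), fix $g$ such that $16\eta\beta^2\le\nu\lambda_1$ and $|\langle N(v,g),v\rangle|\le\frac\nu4\|v\|^2$ on $V$. Define
$$\mathcal W(x)=\exp(\eta|x-g|^2),\qquad\gamma=\nu\lambda_1/2 .$$

**Lemma 7.** *There are constants $C,C_1$ such that, for all $x\in H$ and $t\ge0$,*
$$\mathbb E\mathcal W(u_t)\le C_1\mathcal W(x)^{e^{-\gamma t}},\qquad\|\mathcal E_t\mathcal W(u_t)\|_{L^2(\Omega)}\le e^{Ct}\mathcal W(x)^{(1+e^{-\gamma t})/2}.\tag{15}$$

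*Proof.* Apply Itô's formula to $v=u-g$. The Itô corrections add up to $\sum_k(B_kv+B_kg,B_kg)$, which grows only linearly in $\|v\|$. Young's inequality gives
$$d|v|^2+\nu\|v\|^2dt\le C_0\,dt+dM,\qquad dM=2\sum_k(B_kg,v)\,dW^k.\tag{16}$$
Let $a(s)=c+(\eta-c)e^{-\gamma(t-s)}$ with $c\in\{0,\eta/2\}$. Since $a'\le\gamma a$,
$$2\eta|v_t|^2+\frac\nu2\int_0^ta\|v\|^2\le2a(0)|v_0|^2+2C_0\int_0^ta+\Big[2\int_0^ta\,dM-\frac\nu2\int_0^ta\|v\|^2\Big].$$
Half the quadratic variation of $2\int a\,dM$ is at most
$$8\eta\beta^2\lambda_1^{-1}\int a\|v\|^2\le\frac\nu2\int a\|v\|^2 .$$
So the exponential of the bracket has expectation at most one. The choices $c=0$ and $c=\eta/2$ give the two bounds. ∎

**Lemma 8.** *Let $t>0$. Almost surely, $J_t$ is compact, and $x_n\rightharpoonup x$ implies $u_t(x_n)\to u_t(x)$ strongly.*

*Proof.* A sequence $w_n$ that is bounded in $\mathcal Z$ and satisfies $w_n(s)\rightharpoonup0$ for every $s$ tends to zero in $L^2(0,T;H)$, because $V\subset H$ is compact. So $L$ and $\mathcal J$ map weakly convergent data to sequences that converge in $L^2(0,T;H)$.

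If $\xi_n\rightharpoonup0$, average the inequality $|J_t\xi_n|\le\mathcal E_t|J_s\xi_n|$ over $s\in(0,t)$. This gives $J_t\xi_n\to0$.

Now let $u^n=u(x_n)$. Along a subsequence, $N(u^n,u^n)$ converges weakly in $\mathcal Y$, so $u^n$ converges in $L^2(0,T;H)$. The limit solves (13) and therefore equals $u(x)$. The energy identity gives $|u_t^n-u_t|\le\mathcal E_t|u^n_s-u_s|$, and we average again. ∎

**Lemma 9.** *Almost surely, $u_t\in C^\infty(O)$ for almost every $t>0$.*

*Proof.* Extend the $\sigma_k$ smoothly to $\mathbb R^2$ with compact support, and put $\mathcal K=\nu\Delta+\frac12\sum D_k^2$. We use the linear $L^2$ theory ([KR], and [Kr, Theorem 5.1] with $p=2$), localised by stopping times. It states the following for every real $n$. If $F\in L^2_tH^{n-1}$ and $G_k\in L^2_tH^n$ are adapted, then
$$d\vartheta=(\mathcal K\vartheta+F)\,dt+\sum_k(D_k\vartheta+G_k)\,dW^k,\qquad\vartheta_0=0,\tag{17}$$
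has a unique solution in $L_t^2H^{n+1}(\mathbb R^2)$, and this solution belongs to $C_tH^n$.

We have $\operatorname{curl}(D_ka)=D_k\operatorname{curl}a+\ell_k(\nabla a)$, where $\ell_k$ is linear with smooth coefficients. So the vorticity $\omega=\operatorname{curl}u$ satisfies, in $O$,
$$
\begin{aligned}
d\omega={}&\Big[\mathcal K\omega-\operatorname{div}(u\omega)+\operatorname{curl}f+\tfrac12\sum_k\big(D_k\ell_k(\nabla u)+\ell_k(\nabla B_ku)\big)\Big]dt\\
&+\sum_k\big(D_k\omega+\ell_k(\nabla u)\big)dW^k .
\end{aligned}
$$
Let $(R_n)$ be the statement that $\chi\omega\in L^\infty_tH^{n-1}\cap L^2_tH^n$ almost surely for every $\chi\in C_c^\infty((0,\infty)\times O)$. We know $(R_0)$.

Assume $(R_n)$. Interior div–curl estimates give, locally, $u\in L_t^\infty H^n\cap L_t^2H^{n+1}$ and $B_ku\in L^2_tH^n$. Thus $\vartheta=\chi\omega$ solves (17) with $F\in L^2_tH^{n-1}$ and $G_k\in L_t^2H^n$, apart from the additional drift $-\chi\operatorname{div}(u\omega)$.

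If $n\ge1$, multiplication maps $H^n\times H^n$ to $H^{n-1/2}$. The additional drift then lies in $L^2_tH^{n-3/2}$, and the linear theory gives $(R_{n+1/2})$. It remains to prove $(R_1)$.

Extend $u$ by zero. The extension is divergence-free on $\mathbb R^2$ and lies in $L^4_tL^4\cap L^\infty_tL^2$. We have
$$\chi\operatorname{div}(u\omega)=\operatorname{div}(u\vartheta)-\omega u\cdot\nabla\chi .$$
The last term lies in $L_t^2H^{-1}$, because $\omega u^\perp=\operatorname{div}(u\otimes u)-\nabla|u|^2/2$ in $O$. So $\vartheta$ solves (17) with data of index $n=0$ and the additional drift $-\operatorname{div}(u\vartheta)$.

Regard this as a linear equation for $\vartheta$. It has a solution $\vartheta'\in L^\infty_tL^2\cap L^2_tH^1$. To construct it, stop the data, mollify $u$ in space, and take a weak limit. The $L^2$ energy estimate does not involve the divergence-free drift, so it is uniform.

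The difference $\varrho=\vartheta-\vartheta'$ lies in $L_t^\infty H^{-1}\cap L^2_tL^2$ and solves the homogeneous equation. The symmetric part of $D_k$ in $H^{-1}$ is bounded. This fact and Ladyzhenskaya's inequality give
$$(D_k^2\varrho,\varrho)_{H^{-1}}+\|D_k\varrho\|_{H^{-1}}^2\le C|\varrho|\,\|\varrho\|_{H^{-1}},$$
$$\big|(u\varrho,\nabla(1-\Delta)^{-1}\varrho)\big|\le C\|u\|_{L^4}|\varrho|^{3/2}\|\varrho\|_{H^{-1}}^{1/2}.$$
Apply Itô's formula to the squared $H^{-1}$ norm of a mollification of $\varrho$. Each term converges as the mollification is removed, since $(1-\Delta)^{-1}\varrho\in L^2_tH^2\cap L^4_tW^{1,4}$. After absorbing terms into the viscous dissipation, we obtain
$$d\|\varrho\|_{H^{-1}}^2\le C(1+\|u\|_{L^4}^4)\|\varrho\|^2_{H^{-1}}dt+d(\text{local martingale}).$$
An integrating factor gives $\varrho=0$. This proves $(R_1)$. ∎

## 5. The uncontrollable part of the linearisation contracts

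Fix $x$ and $T$. For a random vector $\varphi\in H$, define pathwise the adjoint state $(\varphi_t)\in L^2(0,T;V)$ by
$$(\mathcal J(0,F)(T),\varphi)=\int_0^T\langle F_t,\varphi_t\rangle\,dt\qquad\text{for all }F\in\mathcal Y.\tag{18}$$
This process is not adapted. The next lemma is a version of the quadratic variation argument of Malliavin calculus (compare [MP, GH]) that needs only energy estimates.

**Lemma 10.** *Let $X\in\mathfrak g$. Suppose that, almost surely, $(Xu_t,\varphi_t)=0$ for almost every $t$. Then the same holds with $[X,B_k]$ in place of $X$, for $k=1,2$.*

*Proof.* By Fubini's theorem, almost every deterministic $s\in(0,T)$ is almost surely an $L^2$-Lebesgue point of $u$ in $H^1$, of $\varphi_\cdot$ in $V$, and of the drift of (9) in $V^*$. Fix such an $s$ and let $\delta\downarrow0$. Write
$$[a]_E^2=\frac1\delta\int_s^{s+\delta}\|a_t\|_E^2\,dt,\qquad W_{s,t}=W_t-W_s .$$
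The symbols $o_{\mathbb P}$ and $O_{\mathbb P}$ refer to convergence and boundedness in probability. A continuous local martingale started at time $s$, with quadratic variation $o(\delta)$ on $[s,s+\delta]$, is uniformly $o_{\mathbb P}(\sqrt\delta)$ there.

*Step 1: expansion of $u$.* Put $r_t=u_t-u_s\in V$ and $m_t=\sum_kB_ku_sW^k_{s,t}$. Write $r=I+m+m'$, where $I$ is the integral of the drift. By the choice of $s$,
$$[r]_V=o(1),\qquad[I]_{V^*}=O(\delta),\qquad[m']_H=o_{\mathbb P}(\sqrt\delta).$$
Since $|I|^2=\langle I,r-\Pi_nm\rangle-(I,(1-\Pi_n)m+m')$, we have
$$[I]_H^2\le2[I]_{V^*}[r-\Pi_nm]_V+[(1-\Pi_n)m+m']_H^2 .$$
Divide by $\delta$, let $\delta\to0$, and then let $n\to\infty$. This gives $[I]_H=o_{\mathbb P}(\sqrt\delta)$, and hence $[r-m]_H=o_{\mathbb P}(\sqrt\delta)$.

*Step 2: a comparison solution.* Let $w$ solve (11) on $[s,T]$ with $F=0$ and $w_s=Xu_s\in H$. Almost surely
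$$\int_s^{s+\delta}\|\mathcal Lw\|_{V^*}=o(\sqrt\delta),\qquad\int_s^{s+\delta}\|B_k(w-w_s)\|_{V^*}^2=o(\delta).$$
Combine these bounds with Step 1 and the boundedness of $X:H\to V^*$. We get
$$Xu_t-w_t=\sum_kC_kW^k_{s,t}+\rho_t,\qquad[\rho]_{V^*}=o_{\mathbb P}(\sqrt\delta),\tag{19}$$
where $C_k=XB_ku_s-B_kXu_s$. By (3), $C_k=[X,B_k]u_s$.

*Step 3: testing.* Take $\chi\in C_c^\infty(\frac12,1)$ with $\int\chi^2=1$, and put $\chi_\delta(t)=\chi((t-s)/\delta)$. Then $\chi_\delta w=L(0,\chi_\delta'w)$. Equivalently,
$$\chi_\delta w=\mathcal J\big(0,\ \chi_\delta'w+\chi_\delta N(u,w)+\chi_\delta N(w,u)\big).$$
This function vanishes at time $T$. So (18) gives
$$\Big|\int\chi_\delta'(w_t,\varphi_t)\,dt\Big|\le C\|N(u,w)+N(w,u)\|_{L^2(s,s+\delta;V^*)}\sqrt\delta\,[\varphi]_V=o(\sqrt\delta).$$
By hypothesis, $\int\chi_\delta'(Xu_t,\varphi_t)\,dt=0$. Subtract and insert (19). Since $[\varphi-\varphi_s]_V\to0$, we find
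$$\sum_k(C_k,\varphi_s)\;\delta^{-1/2}\int\chi_\delta\,dW^k\longrightarrow0\quad\text{in probability}.$$

Choose a subsequence of $\delta=2^{-n}$ along which this convergence is almost sure. Along it, the vectors $\delta^{-1/2}\int\chi_\delta\,dW$ are independent standard Gaussians, so they are almost surely dense in $\mathbb R^2$. Hence $(C_k,\varphi_s)=0$ almost surely. ∎

Let $\Pi$ be the random orthogonal projection onto $\overline{\operatorname{Ran}\mathcal A}$. It is measurable, being the strong limit of $\mathcal A\mathcal A^*(\mathcal A\mathcal A^*+1/n)^{-1}$.

**Proposition 11.** *Almost surely, $\|(I-\Pi)J_T\|\le e^{-\nu\lambda_1T}$.*

*Proof.* Take $\varphi=(I-\Pi)e$, with $e$ in a countable dense subset of $H$. Since $\varphi\perp\operatorname{Ran}\mathcal A$, (18) gives $(B_ku_t,\varphi_t)=0$ for almost every $t$. By Lemma 10 and induction, $(Xu_t,\varphi_t)=0$ for almost every $t$ and all $X\in\mathfrak g$. Lemma 9 and Proposition 5 now give
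$$\langle N(v,u_t),\varphi_t\rangle=0\qquad\text{for almost every $t$ and all }v\in V.$$

For $\xi\in H$, let $y$ solve the equation without stretching, $y=L(\xi,-N(u,y))$. By (12), $|y_T|\le e^{-\nu\lambda_1T}|\xi|$. Moreover,
$$J_T\xi-y_T=\mathcal J(0,-N(y,u))(T),$$
and this vector is orthogonal to $\varphi$ by (18). Hence $(I-\Pi)J_T\xi=(I-\Pi)y_T$. ∎

## 6. The gradient estimate

Let $\mathcal C$ be the class of bounded $C^1$ functions on $H$ with
$$[\Phi]=\sup_x\frac{|D\Phi(x)|}{\mathcal W(x)}<\infty .$$
By (14) and (15), $\mathcal P_t$ preserves $\mathcal C$, and
$$|D\mathcal P_t\Phi(x)|\le\mathbb E\big[\mathcal E_t|D\Phi(u_t)|\big]\le e^{Ct}\mathcal W(x)^{(1+e^{-\gamma t})/2}[\Phi].\tag{20}$$
We use the approximate integration by parts of [HM06]. As in [KNS], compactness replaces quantitative bounds on the Malliavin matrix.

**Proposition 12.** *There are $T_*,C_*>0$ such that $[\mathcal P_{T_*}\Phi]\le\frac14[\Phi]+C_*\|\Phi\|_\infty$ for all $\Phi\in\mathcal C$.*

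*Proof.* *Step 1: compact sets.* Fix $T>0$ and put $\kappa=e^{-\nu\lambda_1T}$. We claim that for every compact $K\subset H$ there is a constant $C_{K,T}$ with
$$|D\mathcal P_T\Phi(x)|\le2C_1\kappa\,\mathcal W(x)[\Phi]+C_{K,T}\|\Phi\|_\infty,\qquad x\in K.\tag{21}$$

Let $\Theta_0=0,\Theta_1,\dots$ be norm-dense among the finite-rank operators $H\to L^2(0,T;\mathbb R^2)$. Fix $x$. The operator $\Pi J_T$ is compact and has range in $\overline{\operatorname{Ran}\mathcal A}$. So it is a norm limit of operators $\mathcal A\Theta_i$. Proposition 11 gives
$$\inf_i\|J_T-\mathcal A\Theta_i\|\le\kappa\quad\text{almost surely}.$$
By dominated convergence and (15), there is $n$ with
$$\mathbb E\Big[\mathcal W(u_T)\min_{i\le n}\|J_T-\mathcal A\Theta_i\|\Big]<2C_1\kappa\,\mathcal W(x).$$

Approximate in $L^3(\Omega)$ the indicator of the event that $i$ is the first minimiser. We use functions $F_i$ of finitely many values of $W$ that are smooth and bounded, with bounded derivatives. Since $\mathcal W(u_T)\|\mathcal A\|\in L^{3/2}(\Omega)$, we can arrange that $\Theta=\sum_{i\le n}F_i\Theta_i$ satisfies
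$$\mathbb E\big[\mathcal W(u_T)\|J_T-\mathcal A\Theta\|\big]<2C_1\kappa\,\mathcal W(x).\tag{22}$$
For fixed $\Theta$, both sides are continuous in $x$, by pathwise smoothness and the moment bounds. So finitely many such $\Theta$ serve for all $x\in K$.

For deterministic $e\in L^2(0,T;\mathbb R^2)$, differentiate the Cameron–Martin formula for the control $h=re$ at $r=0$. This gives
$$\mathbb E\big[F_i\,D\Phi(u_T)\mathcal Ae\big]=\mathbb E\Big[\Phi(u_T)\Big(F_i\int_0^Te\cdot dW-\partial_eF_i\Big)\Big],$$
where $\partial_e$ is the derivative in the direction $\int_0^\cdot e$. Differentiation under the expectation is justified. Indeed, by (14), (15) and Hölder's inequality for the Cameron–Martin density, $\mathcal W(u_T)\|\mathcal A\|$ is bounded in $L^{4/3}(\Omega)$ for $|r|\le1$.

The right side is at most $C\|\Phi\|_\infty\|e\|_{L^2}$. Take $e=\Theta_i\xi$ and write
$$D\mathcal P_T\Phi(x)\xi=\mathbb E\big[D\Phi(u_T)(J_T-\mathcal A\Theta)\xi\big]+\mathbb E\big[D\Phi(u_T)\mathcal A\Theta\xi\big].$$
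Together with (22), this proves (21).

*Step 2: all of $H$.* Let $C_2=e^C$, with $C$ from (15). Choose $T$ so that $2C_1C_2^2\kappa\le\frac18$, and put $T_*=T+1$. By (20), the desired bound holds outside some ball $\{|x-g|\le R\}$.

For $x$ in this ball, (16) gives a deterministic time $t_0\in(0,1)$ with $\mathbb E\|u_{t_0}-g\|^2\le C_R$. Put $\Psi=\mathcal P_{1-t_0}\Phi$. Then $[\Psi]\le C_2[\Phi]$ and
$$|D\mathcal P_{T_*}\Phi(x)|\le\mathbb E\big[\mathcal E_{t_0}|D\mathcal P_T\Psi(u_{t_0})|\big].$$
The set $K=\{y\in g+V:\|y-g\|\le\rho\}$ is compact in $H$. By (21) and (15), the event $\{u_{t_0}\in K\}$ contributes at most
$$\tfrac18\mathcal W(x)[\Phi]+C_\rho\|\Phi\|_\infty .$$
By (20), (15) and the Cauchy–Schwarz inequality, the complementary event contributes at most $C_{R,T}\,\rho^{-1}[\Phi]$. Choose $\rho$ large. ∎

## 7. Irreducibility

**Proposition 13.** *Let $T>0$, and let $\mathcal N\subset H$ be open with $\mathcal P_T(0,\mathcal N)>0$. Then $\inf_{|x|\le R}\mathcal P_T(x,\mathcal N)>0$ for every $R$.*

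*Proof.* *Step 1: fast stirring.* Fix $x\in H$, $a\in\mathbb R$ and $k$. Let $u^\delta$ solve (9) on $[0,\delta]$ with $h_k=a/\delta$ and the other component of $h$ zero. We claim that
$$u^\delta_\delta\to e^{aB_k}x\quad\text{in }L^2(\Omega;H)\text{ as }\delta\to0.\tag{23}$$

Inequality (16) acquires the additional term $2(a/\delta)(B_kg,v)\,dt$. It follows that
$$\sup_{t\le\delta}\big(\mathbb E|u^\delta_t-g|^2\big)^{1/2}\le|x-g|+(C_0\delta)^{1/2}+2|a|\beta,\qquad\mathbb E\int_0^\delta|\nabla u^\delta|^2\le C .$$
The solution does not depend on the extension $g$. Applying the first bound with ever thinner extensions, we obtain from (10)
$$\limsup_{\delta\to0}\mathbb E|u_\delta^\delta|^2\le|x|^2.\tag{24}$$

The means $m^\delta(s)=\mathbb Eu^\delta_{\delta s}$, for $0\le s\le1$, are bounded in $H$. For $\xi\in\mathcal V$ they satisfy
$$(m^\delta(s),\xi)=(x,\xi)-a\int_0^s(m^\delta,B_k\xi)+O(\sqrt\delta).$$
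Every subsequence therefore has a further subsequence that converges weakly, at each $s$, to a weak solution of $m'=aB_km$ with $m(0)=x$. Since $\mathcal V$ is a core, this solution is $e^{saB_k}x$. So $\mathbb Eu^\delta_\delta\rightharpoonup e^{aB_k}x$. Expanding $\mathbb E|u_\delta^\delta-e^{aB_k}x|^2$ and using (24) proves (23).

*Step 2: conclusion.* Let $\mathcal S=\{x:\mathcal P_T(x,\mathcal N)>0\}$. Suppose that $e^{aB_k}x\in\mathcal S$. By pathwise continuity, $\mathcal P_{T-\delta}(y,\mathcal N)>0$ for all small $\delta$ and all $y$ in a fixed neighbourhood of $e^{aB_k}x$. By (23) and Girsanov's theorem, $\mathcal P_\delta(x,\cdot)$ charges this neighbourhood for small $\delta$. Hence $x\in\mathcal S$. This shows that $\mathcal S$ is $\mathcal G$-invariant.

By Lemma 8 and Fatou's lemma, $\mathcal P_T(\cdot,\mathcal N)$ is weakly lower semicontinuous on bounded sets. Since $0\in\mathcal S$, Proposition 6 shows that every $\mathcal G$-orbit meets $\mathcal S$. Thus $\mathcal S=H$. Weak compactness of balls gives the uniform lower bound. ∎

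## 8. Proof of Theorem 1

We follow the weak Harris argument of [HM08, HMS]. Write $\mathcal P=\mathcal P_{T_*}$, and let $\mathsf T_c$ denote the optimal transport cost for a cost function $c$. Define
$$\rho(x,y)=\inf\int_0^1\mathcal W(\ell(s))\,|\ell'(s)|\,ds,\qquad d=1\wedge4C_*\rho,$$
where the infimum is over piecewise $C^1$ paths $\ell$ from $x$ to $y$. The metric $d$ induces the norm topology, and $d(x,y)\ge c\,(1\wedge|x-y|)$. We need three facts.

**(i) Local contraction.** If $d(x,y)<1$, then $\mathsf T_d(\mathcal P(x,\cdot),\mathcal P(y,\cdot))\le\frac12d(x,y)$.

Let $\Phi$ be 1-Lipschitz for $d$, normalised so that $\|\Phi\|_\infty\le1$. With a smooth probability density $k_n$ supported in the unit ball of $\Pi_nH$, put
$$\Phi_n(g+v)=\int\Phi\big(g+(1-\tfrac1n)\Pi_nv+\tfrac1n\xi\big)k_n(\xi)\,d\xi .$$
Then $\Phi_n\in\mathcal C$ and $\Phi_n\to\Phi$ pointwise. Convexity of $|\cdot|^2$ gives $[\Phi_n]\le4C_*e^{\eta/n}$. Proposition 12 now yields $|\mathcal P\Phi(x)-\mathcal P\Phi(y)|\le2C_*\rho(x,y)$. Kantorovich duality gives (i).

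**(ii) Smallness of bounded sets.** On each bounded set, $\mathsf T_d(\mathcal P(x,\cdot),\mathcal P(y,\cdot))\le1-\epsilon$ for some $\epsilon>0$.

Apply Proposition 13 to a ball of $d$-diameter at most $\frac12$ centred in the support of $\mathcal P(0,\cdot)$, and use the independent coupling.

**(iii) A Lyapunov function.** By (15), $\mathcal P\mathcal W\le\frac12\mathcal W+K$ for some constant $K>0$.

Put $S=\mathcal W(x)+\mathcal W(y)$ and $\tilde d=(d\cdot(1+\alpha S))^{1/2}$, with $\alpha>0$. By the Cauchy–Schwarz inequality and (iii),
$$\mathsf T_{\tilde d}(\mathcal P(x,\cdot),\mathcal P(y,\cdot))^2\le\mathsf T_d(\mathcal P(x,\cdot),\mathcal P(y,\cdot))\,\big(1+2\alpha K+\tfrac12\alpha S\big).$$
The ratio of the right side to $\tilde d(x,y)^2$ is at most

- $\frac12(1+2\alpha K)$ if $d<1$;
- $(1-\epsilon)(1+2\alpha K)$ if $d=1$ and $S\le8K$;
- $(1+6\alpha K)/(1+8\alpha K)$ if $d=1$ and $S>8K$.

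For small $\alpha$, all three numbers are below one. We iterate, using convexity of the transport cost [Vi, Theorem 4.8]. There is $q<1$ such that, for every $\Phi$ as in the theorem,
$$|\mathcal P^n\Phi(x)-\mathcal P^n\Phi(y)|\le Cq^n(\mathcal W(x)+\mathcal W(y)).\tag{25}$$

The semigroup is Feller. By (16) and compactness of $V\subset H$, the time-averaged laws of the solution started at $g$ are tight. The Krylov–Bogoliubov theorem gives an invariant measure $\mu$, and $\mu(\mathcal W)\le C_1$ by (15).

Integrate (25) against $\mu(dy)$, and use (15) for intermediate times. For some $c\in(0,\gamma]$ we get
$$|\mathcal P_t\Phi(x)-\mu(\Phi)|\le Ce^{-ct}\mathcal W(x).$$
Thus $\mathcal P_t\Phi\to\mu(\Phi)$ pointwise and boundedly, which implies that $\mu$ is unique.

To improve the prefactor, let $t_1=\gamma^{-1}\log(1+|x-g|^2)$. By (15), $\mathcal P_{t_1}\mathcal W(x)\le C_1e^\eta$. Therefore
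$$|\mathcal P_t\Phi(x)-\mu(\Phi)|\le Ce^{-c(t-t_1)}$$
for $t\ge t_1$, and this bound is trivial for $t<t_1$. Since $c\le\gamma$, the first estimate of the theorem follows.

Finally, put $\bar\Phi=\Phi-\mu(\Phi)$. The first estimate, the Markov property and (16) give
$$\big|\mathbb E[\bar\Phi(u_s)\bar\Phi(u_{s+r})]\big|\le Ce^{-cr}\,\mathbb E(1+|u_s|^2)\le Ce^{-cr}(1+|x|^2).$$
Integrating in $s$ and $r$ proves the second estimate. ∎

## Appendix. The invariant measure of the scheme of [DLW]

This appendix is independent of the rest of the paper. For general boundary data, [DLW] leave open whether their Crank–Nicolson scheme has an invariant measure, and whether its laws converge without time averaging. Both statements hold, for every power-law exponent $p\in(1,\infty)$, every time step $\tau$ and every gradient discretisation that they admit.

Give the finite-dimensional space of discretely divergence-free velocities the reconstructed $L^2$ norm. One step $v\mapsto v'$ of the scheme reads
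$$v'-v+\tau\mathsf A(m)=\xi\,(\mathsf Bm+\mathsf b),\qquad m=\tfrac12(v+v'),\qquad\xi\sim N(0,\tau).$$
Here $\mathsf B$ is skew and $\mathsf b$ is a fixed vector. The map $\mathsf A$ is monotone and satisfies
$$(\mathsf A(m),m)\ge c|m|^p-C,\qquad|\mathsf A(m)|\le C(1+|m|^{p-1}).$$
Testing with $m$ gives
$$|v'|^2\le|v|^2-c|m|^p+C\big(1+|\xi|^{p/(p-1)}\big).$$
On the event $|\xi|\le1$, the equation itself gives $|v|\le C(1+|m|^p)$. Hence
$$\mathbb E|v'|^2\le|v|^2-c|v|+C .$$
Summing over the steps shows that the time-averaged laws are tight. By monotonicity each step is nonexpansive, so the chain is Feller and has an invariant measure.

The expected distance between two solutions with the same noise is nonincreasing. Its Cesàro means tend to zero, as shown in the proof of the uniqueness theorem in [DLW]. So the distance itself tends to zero. Consequently the laws converge weakly to the invariant measure from every initial state.
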